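\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{unremark}{Remark}
\newtheorem*{unremarks}{Remarks}

\newcommand{\Em}[1]{\textbf{#1}}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\HH{{\mathcal H}}
\def\JJ{{\mathcal J}}
\def\ee{\varepsilon}
\def\one{{\bf 1}}
\def\vol{{\rm vol}}
\def\Xh{\widehat{X}}

\begin{document}

\begin{center}
{\large \bf Determinantal point processes on homogeneous spaces\\
are isomorphic to Poisson processes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
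\end{center}

\noindent{\bf Abstract:}
Let $G$ be a unimodular group of isometries acting transitively on a
noncompact Riemannian manifold.  We prove that every nonempty
determinantal point process with a continuous, Hermitian, $G$-invariant
kernel is $G$-equivariantly isomorphic to a Poisson process.  Neither
amenability of $G$ nor decay of the kernel is assumed.  For instance,
the zero set of the power series with independent complex Gaussian
coefficients is an invertible, isometry-equivariant function of a
Poisson process in the hyperbolic plane.  The proof reveals the points
in random order.  A covering property, which says that one revealed
point suppresses at most one other, turns this procedure into a
deterministic thinning of Poisson noise.  The unused noise is then
stored in the distances between close pairs of points.

\section{Introduction} \label{sec:intro}

This paper is about the isomorphism problem for point processes with
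repulsion.  Two random objects whose laws are invariant under a group
$G$ are \Em{isomorphic} if there is a measure preserving bijection
between conull subsets of their sample spaces that commutes almost surely
with each element of $G$.  If the map is not required to be invertible,
its image is called a \Em{factor}.  The following special case shows
what we prove.

\begin{thm} \label{th:zeros}
Let $a_0, a_1, \ldots$ be independent standard complex Gaussian
variables and let $X$ be the zero set of $\sum_n a_n z^n$ in the unit
disk.  Under the group of all hyperbolic isometries, $X$ is isomorphic to
the Poisson process whose intensity measure is hyperbolic area.
\end{thm}

The process $X$ is determinantal~\cite{PV}.  We know of no earlier proof
that it is even a factor of a Poisson process.
Theorem~\ref{th:zeros} follows from the general results of
Section~\ref{sec:results}; see Section~\ref{sec:examples}.

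\subsection{Classical isomorphism theorems}

For amenable groups, the theory of Ornstein~\cite{Orn} and Ornstein and
Weiss~\cite{OW} gives criteria for a process to be isomorphic to an
independent one.  Lyons and Steif~\cite{LS} used it to prove that
stationary determinantal processes on $\Z^d$ are isomorphic to Bernoulli
shifts, and Lyons and Thom~\cite{LT} extended this to finitely generated
amenable groups.  In the continuum the role of a Bernoulli shift is played
by a Poisson process.  Osada~\cite{Osada} proved that a determinantal
point process on $\R^d$ with a translation invariant kernel is isomorphic
to a Poisson process, again by means of the Ornstein--Weiss theory.

For nonamenable groups these criteria are not available.  A factor of a
Bernoulli shift need not be isomorphic to one~\cite{Popa}, and for
natural processes the second property is much harder to establish than
the first; see the discussion in~\cite{Hayes}.  Poisson processes of
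different intensities are known to be isomorphic on $\R^d$~\cite{OW,SW}
and on locally compact groups~\cite{Wilkens}.
Bowen~\cite[Section~8]{Bowen} asks which actions of a general locally
compact group behave like Bernoulli shifts, and asks in particular about
the entropy of Gaussian analytic functions on the disk.

\subsection{Generalizations}

Lyons and Thom left open whether determinantal processes on nonamenable
groups are factors of Bernoulli shifts.  This was recently proved for all
countable groups, and for all invariant strong Rayleigh measures on them,
in~\cite{OAI}.  That theorem concerns a discrete index set and produces a
factor map.  Among the continuous processes, Osada's theorem covers
neither the hyperbolic ones nor the Ginibre process, whose kernel is
invariant only up to phases.  This leaves the following problem.

\begin{prob} \label{prob}
Let $X$ be a determinantal point process on a homogeneous space, with a
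kernel invariant under a possibly nonamenable group.  Is $X$ a factor of
a Poisson process?  Is it isomorphic to one?
\end{prob}

We answer both questions affirmatively for continuous Hermitian kernels
and unimodular groups of Riemannian isometries.

The main idea comes from the work of Pemantle and Peres~\cite{PP} on
concentration of measure.  They sample a process with $k$ points in $k$
steps, taking the points in uniformly random order; for determinantal
processes this algorithm goes back to~\cite{HKPV}.  They then use the
\Em{stochastic covering property}: revealing a point pushes down the
conditional law of the others, but by at most one point.  For them this
bounds the increments of a martingale.  We run the same procedure with
infinitely many points.  It becomes an equation driven by Poisson noise,
and covering becomes the Lipschitz estimate that makes the solution
unique.  As a result, the product of $X$ with an independent Poisson
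process is isomorphic to a Poisson process.  A second argument removes
the independent factor.

Several other ingredients are borrowed.  Representing a point process as
the part of a Poisson process under the graph of its conditional
intensity is classical; see~\cite{BM}, and~\cite{GK} for spatial
processes.  Conditional intensities of determinantal processes were
studied by Georgii and Yoo~\cite{GY}.  The alternating upper and lower
bounds of Section~\ref{ss:sampling} are those used for exact sampling of
repulsive systems in~\cite{HN}.  Nam, Sly and Zhang~\cite{NSZ}
constructed a factor of IID as the strong solution of a stochastic
equation.  The positions of isolated points serve as a source of
randomness in~\cite{HLS,SW}, and the use of Baire's theorem to find
isomorphisms is due to Burton and Rothstein~\cite{BR}.

Section~\ref{sec:covering} defines the covering property in infinite
volume and verifies it for determinantal processes.  The results are
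stated in Section~\ref{sec:results} and proved in
Section~\ref{sec:proofs}.  Examples are collected in
Section~\ref{sec:examples}.

\section{Birth rates and the covering property} \label{sec:covering}

Throughout, $M$ is a connected noncompact Riemannian manifold and $G$ is
a closed, transitive, unimodular subgroup of its isometry group.  Fix
$o \in M$.  We write $d$ for distance, $dx$ for volume, and $B_r$ for the
ball of radius $r$ about $o$.  Point processes are simple, and are viewed
as random locally finite sets with the vague topology.  The
\Em{intensity} ${\rm int}(Y)$ of an invariant point process $Y$ is its
mean number of points per unit volume.

Unimodularity enters only through the \Em{mass transport
principle}~\cite{BS,Last}, which we use in two forms.  Let $\Delta$ be an
invariant point process of finite intensity.  If $m(y,x) \geq 0$ is
defined equivariantly for $y \in \Delta$ and $x \in M$, possibly using
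further jointly invariant data, then
\begin{equation} \label{eq:mtp}
\int_M m(y,x) \, dx \leq c \ \mbox{ for all } y \in \Delta
\quad \Longrightarrow \quad
\E \sum_{y \in \Delta} m(y,o) \leq c \; {\rm int}(\Delta) \, .
\end{equation}
Secondly, an equivariant map from $\Delta$ to itself is almost surely
finite-to-one.

Let $X$ be an invariant point process of intensity $\rho \in (0,\infty)$.
Give its points independent \Em{birth times} $t_x$, uniform on $[0,1)$.
Let $X_{<t}$ be the set of points born before time $t$, and let $H_t$ be
this set together with its birth times.  A \Em{birth rate} for $X$ is a
Borel function $\lambda_t (Y,x) \geq 0$ of $t \in [0,1)$, a locally
finite set $Y$ and a point $x$, such that
$\lambda_t (gY,gx) = \lambda_t (Y,x)$ for $g \in G$ and
\begin{equation} \label{eq:rate}
\E \sum_{x \in X} F(x, t_x, H_{t_x}) = \int_0^1 \!\! \int_M
   \E \big[ F(x,t,H_t) \, \lambda_t (X_{<t}, x) \big] \, dx \, dt
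\end{equation}
for every Borel $F \geq 0$.

\begin{defn}[covering property] \label{def:cover}
The process $X$ has the covering property if it has a birth rate with the
following three properties.
\begin{itemize}
\item[(C1)] $\lambda_t (Y,x) \leq \rho / (1-t)$.
\item[(C2)] If $Y \subseteq Y'$ then
$\lambda_t (Y,x) \geq \lambda_t (Y',x)$.
\item[(C3)] If $Y \subseteq Y'$ are jointly invariant point processes of
finite intensity, then
$$\E \big[ \lambda_t (Y,o) - \lambda_t (Y',o) \big]
   \leq \frac{{\rm int} (Y' \setminus Y)}{1-t} \, .$$
\end{itemize}
\end{defn}

At time $t$ each unborn point is born at rate $1/(1-t)$.  Thus (C2) and
(C3) say that an extra revealed point depresses the unborn points, and
removes at most one of them.  They are the infinite volume analogue of
the stochastic covering property of~\cite[Section~3]{PP}.  The Poisson
process of intensity $\rho$ has the covering property, with
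$\lambda \equiv \rho$.

By an \Em{invariant kernel} we mean a nonzero continuous Hermitian
function $K$ on $M \times M$ with two properties.  It defines an operator
$0 \leq K \leq 1$ on $L^2(M)$.  Also, for each $g \in G$ there is a
function $c_g$ of modulus one such that either
\begin{equation} \label{eq:gauge}
K(gx,gy) = c_g(x) \, \overline{c_g(y)} \, K(x,y) \qquad (x,y \in M)
\end{equation}
or the same identity holds with $K(x,y)$ replaced by its complex
conjugate.  The \Em{determinantal process} with kernel $K$ has correlation
functions $\rho_n (x_1 , \ldots , x_n) = \det [K(x_i,x_j)]$.  It is
invariant, with intensity $\rho = K(o,o) > 0$.

\begin{pr} \label{pr:cover}
A determinantal process with an invariant kernel has the covering
property.
\end{pr}

\begin{proof}
Write $K(x,y) = \ip{k_y}{k_x}$, where $x \mapsto k_x$ is a continuous map
into a Hilbert space $\HH$ which these vectors span.  For
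$B \subseteq M$ define the operator $A_B$ on $\HH$ by
$$\ip{A_B u}{u} = \int_B |\ip{u}{k_x}|^2 \, dx \, ,$$
and put $A = A_M$.  The condition $K \leq 1$ says that $A \leq 1$.
By~\eqref{eq:gauge}, each $g \in G$ induces a unitary or antiunitary
operator that sends $k_x$ to a unit multiple of $k_{gx}$, and this
operator commutes with $A$.  Define
\begin{equation} \label{eq:lambda}
\lambda_t (Y,x) := \inf \Big\{ \big\langle (1-tA)^{-1} (k_x - u) ,
   k_x - u \big\rangle \, : \, u \in {\rm span} \{ k_y : y \in Y \}
   \Big\} \, .
\end{equation}
This function is Borel and invariant, and it satisfies (C1) and (C2).

\medskip\noindent{\em Proof of~\eqref{eq:rate}.}
Let $B$ be a ball, and define $\lambda_t^B$ by~\eqref{eq:lambda} with
$A_B$ in place of $A$.  The process $X_{<t}$ is determinantal with kernel
$tK$, whose norm is less than one.  By the formula for its Janossy
densities (see~\cite{GY}), the probability density for the points of $B$
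born before time $t$ to be exactly $y_1 , \ldots , y_n$, with prescribed
birth times, is
$$j_t (y_1 , \ldots , y_n) = \det (1 - t A_B) \,
   \det \big[ \ip{(1 - t A_B)^{-1} k_{y_j}}{k_{y_i}} \big] \, .$$
The density for the same event together with a birth at $x \in B$ at time
$t$ is $j_t (y_1 , \ldots , y_n , x)$.  Indeed, in each case one takes
the Janossy densities of $X$ in $B$ and integrates out the unlisted
points, with a factor $1-t$ for each.  A Gram determinant grows by the
squared distance of the new vector from the span of the old ones, so
$$j_t (y_1 , \ldots , y_n , x) = j_t (y_1 , \ldots , y_n) \,
   \lambda_t^B (\{ y_1 , \ldots , y_n \} , x) \, .$$
Hence~\eqref{eq:rate} holds with $\lambda_t^B (X_{<t} \cap B , x)$ in
place of $\lambda_t (X_{<t} , x)$, provided that $F$ vanishes for
$x \notin B$ and depends on $H_t$ only through its points in $B$.

We claim that $\lambda_t^B (Y \cap B , x) \to \lambda_t (Y,x)$ as
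$B \uparrow M$.  The operators $(1 - tA_B)^{-1}$ increase strongly to
$(1-tA)^{-1}$.  Using a fixed $u$ in the infimum gives the upper bound.
For the lower bound, the minimizers $u_B$ are bounded, so along a
subsequence they converge weakly to some $u$ in the closed span of
$\{ k_y : y \in Y \}$.  For a fixed ball $B'$, monotonicity and weak lower
semicontinuity show that the lower limit along this subsequence is at
least $\ip{(1 - tA_{B'})^{-1} (k_x - u)}{k_x - u}$.  Letting
$B' \uparrow M$ proves the claim.  Since $\lambda_t^B \leq \rho/(1-t)$,
dominated convergence gives~\eqref{eq:rate} for bounded $F$ that involve
only a bounded region and times at most $t_0 < 1$.  The general case
follows by a monotone class argument.

\medskip\noindent{\em Proof of {\rm (C3)}.}
Put $T = (1-tA)^{-1/2}$ and $\Delta = Y' \setminus Y$.  Let $v_x$ be the
component of $T k_x$ orthogonal to all $T k_y$ with $y \in Y$, and let $D$
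be the closed span of $\{ v_y : y \in \Delta \}$.  Then
\begin{equation} \label{eq:diff}
\lambda_t (Y,x) - \lambda_t (Y',x) = \| P_D \, v_x \|^2 \, ,
\end{equation}
where $P_D$ is the orthogonal projection onto $D$.  Because
$TAT \leq 1/(1-t)$, we also have
\begin{equation} \label{eq:bessel}
\int_M |\ip{v_x}{b}|^2 \, dx \leq \frac{\| b \|^2}{1-t}
   \qquad (b \in \HH) \, .
\end{equation}

We must divide $P_D$ among the points of $\Delta$ in an equivariant way.
Let $Q : \HH \to \ell^2 (\Delta)$ be the operator
$Qu = (\ip{u}{v_y})_{y \in \Delta}$, defined whenever this sequence is
square summable.  It is closed and its kernel is $D^\perp$.
Apply~\eqref{eq:mtp} to $m(y,x) = |\ip{v_x}{v_y}|^2$,
using~\eqref{eq:bessel} and $\| v_y \|^2 \leq \rho / (1-t)$.  We find that
almost surely $v_x$ lies in the domain of $Q$ for almost every $x$.  Since
$x \mapsto v_x$ is continuous, the closure of the domain contains $D$.  So
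$Q$ is densely defined, and it has a polar decomposition $Q = U |Q|$ in
which $U$ is a partial isometry with initial space $D$.  Let
$b_y = U^* e_y$, where $(e_y)$ is the standard basis of $\ell^2(\Delta)$.
Then $\| b_y \| \leq 1$ and
$$\| P_D \, v_x \|^2 = \| U v_x \|^2
   = \sum_{y \in \Delta} |\ip{v_x}{b_y}|^2 \, .$$
The polar decomposition is obtained from $Q$ by spectral calculus, so it
depends measurably on $(Y,Y')$.  Moving $(Y,Y')$ by an element of $G$
changes $Q$ only by unitary or antiunitary maps of $\HH$, a relabeling of
$\Delta$ and phases on the coordinates.  Therefore
$m(y,x) = |\ip{v_x}{b_y}|^2$ is equivariant.  By~\eqref{eq:bessel} its
integral over $x$ is at most $1/(1-t)$, and (C3) follows
from~\eqref{eq:mtp} and~\eqref{eq:diff}.
\end{proof}

We need one further property, which excludes hard cores.  An
\Em{$r$-pair} of $X$ is a two element set $\{ x,y \} \subseteq X$ such
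that $d(x,y) < r$ and no other point of $X$ is within distance $4r$ of $x$
or $y$.  We say that $X$ \Em{has close pairs} if there are arbitrarily
small $r$ for which $r$-pairs occur with positive probability.  Poisson
processes clearly have close pairs.

\begin{pr} \label{pr:pairs}
A determinantal process with an invariant kernel has close pairs.
\end{pr}

\begin{proof}
We have $\rho_2 (o,y) = \rho^2 - |\ip{k_y}{k_o}|^2$.  Suppose that this
continuous function vanishes on $B_r$.  Then $k_y$ is parallel to $k_o$
for $y \in B_r$, and hence for all $y$ by homogeneity and connectedness.
This gives $\ip{A k_o}{k_o} = \infty$, a contradiction.  So the ordered
pairs $(x,y)$ with $d(x,y) < r$ have positive intensity.  Fischer's
inequality gives $\rho_3 (x,y,z) \leq \rho \, \rho_2 (x,y)$.  Thus the
pairs having a third point within $5r$ of $x$ account for at most a
fraction $\rho \, \vol (B_{5r})$ of this intensity, which is less than one
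for small $r$.
\end{proof}

\section{Results} \label{sec:results}

The first result says that sampling in random order can be carried out in
infinite volume, and that it loses no information.  Let $\Pi$ be the
Poisson process with intensity $dx \, dt \, du \, dw$ on
$$M \times [0,1) \times [0,\infty) \times [0,1] \, .$$
We call its points \Em{candidates}, and we call their coordinates the
location, time, height and message.  The group acts on the location.  The
message plays no part until Section~\ref{ss:writing}.  For
$S \subseteq \Pi$, let $S_{<t}$ be the set of locations of the elements of
$S$ whose time is less than $t$.  Consider the equation
\begin{equation} \label{eq:fixed}
S = \big\{ (x,t,u,w) \in \Pi \, : \, u < \lambda_t (S_{<t} , x) \big\} \, .
\end{equation}
Let $\Xh$ denote $X$ with independent marks $(t_x , a_x , w_x)$, uniform
on $[0,1]^3$, attached to its points.  Products of processes always refer
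to independent copies.

\begin{thm}[sampling by thinning] \label{th:thin}
Suppose that $X$ has the covering property.  Then almost surely
equation~\eqref{eq:fixed} has exactly one solution, and the set
$\sigma (\Pi)$ of its locations has the law of $X$.  Moreover there is an
isomorphism $\Pi \cong \Xh \times \Pi'$, with $\Pi'$ a copy of $\Pi$,
under which $\sigma (\Pi) = X$.
\end{thm}

\begin{thm}[covering implies isomorphism to Poisson] \label{th:main}
An invariant point process that has the covering property and has close
pairs is isomorphic to the Poisson process on $M$ of any given positive
intensity.
\end{thm}

Combining this with Propositions~\ref{pr:cover} and~\ref{pr:pairs} gives
the answer to Problem~\ref{prob}.

\begin{thm}[determinantal processes] \label{th:det}
Let $G$ be a closed, transitive, unimodular group of isometries of a
connected noncompact Riemannian manifold $M$.  Every determinantal point
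process on $M$ with an invariant kernel is $G$-equivariantly isomorphic to
the Poisson process of intensity one.
\end{thm}

\begin{unremarks}
$(i)$ When $K$ is a projection we have $A = 1$, and
$(1-t) \lambda_t (Y,x)$ is the squared distance from $k_x$ to the span of
$\{ k_y : y \in Y \}$.  Equation~\eqref{eq:fixed} is then the algorithm
of~\cite{HKPV} and~\cite{PP}, with the step number replaced by a
continuous time.

$(ii)$ The factor map $\sigma$ is explicit, as is the rate of convergence
of the iteration that computes it; see~\eqref{eq:factorial}.  The
isomorphism in Theorem~\ref{th:main} comes from a category argument.  We do
not claim that either map is finitary, and we do not treat groups that
fail to be unimodular.
\end{unremarks}

\section{Proofs} \label{sec:proofs}

\subsection{The classical tools}

We use the following form of Watanabe's characterization of Poisson
processes~\cite[Theorem~II.4.8]{JS}.  Suppose that an adapted marked point
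process has at most one point at each time, and that its compensator is a
deterministic measure giving no mass to any single time.  Then it is a
Poisson process with that measure as its intensity.

We also use a standard consequence of Lusin's theorem.

\begin{lem} \label{lem:lusin}
Let $\zeta_n$ and $\zeta$ be random elements of a Polish space, all with
the same law, and suppose that $\zeta_n \to \zeta$ in probability.  Then
$f(\zeta_n) \to f(\zeta)$ in probability for every Borel map $f$ into a
Polish space.
\end{lem}

\begin{proof}
Choose a compact set of probability at least $1 - \ee$ on which $f$ is
uniformly continuous.  Both $\zeta_n$ and $\zeta$ lie in it with
probability at least $1 - 2\ee$.
\end{proof}

Finally, let $Z$ denote the Poisson process on $M \times [0,\infty)$ with
intensity $dx \, ds$.  Replacing $[0,\infty)$ by another standard
nonatomic measure space that is infinite and $\sigma$-finite gives an
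isomorphic process, which we call a copy of $Z$.  In particular $\Pi$ is
a copy of $Z$, and $Z \cong Z \times Z$.  Since $G$ is noncompact, $Z$ is
mixing and therefore ergodic.

\subsection{Proof of Theorem~\ref{th:thin}} \label{ss:sampling}

\noindent{\em Uniqueness.}
By (C1), only candidates with $u < \rho / (1-t)$ can belong to a solution.
For a set $S$ of such candidates, $S_{<t}$ is locally finite for each
$t < 1$.  Let $\Psi (S)$ be the right-hand side of~\eqref{eq:fixed}.  By
(C2), the map $\Psi$ reverses inclusions.  Put $S^0 = \emptyset$ and
$S^{n+1} = \Psi (S^n)$.  Then
$$S^0 \subseteq S^2 \subseteq \cdots \subseteq S^3 \subseteq S^1 \, ,$$
and every solution contains the even terms and is contained in the odd
terms.

Let $\delta_n (t)$ be the intensity of the locations of those elements of
$S^n \triangle S^{n+1}$ whose time is less than $t$.  The set $S^n_{<s}$
is an equivariant function of the candidates with time less than $s$.  So
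Mecke's formula gives, for $n \geq 1$,
$$\delta_n (t) = \int_0^t \E \big| \lambda_s (S^{n-1}_{<s} , o)
   - \lambda_s (S^n_{<s} , o) \big| \, ds
   \leq \int_0^t \frac{\delta_{n-1} (s)}{1-s} \, ds \, .$$
The inequality is (C3), which applies because $S^{n-1}$ and $S^n$ are
nested.  Put $L(t) = -\log (1-t)$.  By (C1) we have
$\delta_0 (t) \leq \rho L(t)$, and induction yields
\begin{equation} \label{eq:factorial}
\delta_n (t) \leq \rho \, \frac{L(t)^{n+1}}{(n+1)!} \, .
\end{equation}
Thus the even and odd terms almost surely have the same limit
$\Phi (\Pi)$.  This is an equivariant Borel function of $\Pi$, and any
solution must equal it.

\medskip\noindent{\em Existence and invertibility.}
Start from independent $\Xh$ and $\Pi'$, and abbreviate
$\Lambda (x,t) = \lambda_t (X_{<t} , x)$.  Define
\begin{align*}
S &= \big\{ (x , t_x , a_x \Lambda (x,t_x) , w_x) : x \in X \big\} \, , \\
S' &= \big\{ (x , t , u + \Lambda (x,t) , w) : (x,t,u,w) \in \Pi'
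   \big\} \, .
\end{align*}
Use the filtration that reveals by time $t$ the marked points of $\Xh$ and
the points of $\Pi'$ whose times are at most $t$.  The function $\Lambda$
is predictable.  By~\eqref{eq:rate} and the independence of $\Pi'$ and of
the marks $(a_x , w_x)$, the process $\Xh$ has compensator
$\Lambda \, dx \, dt \, da \, dw$.  In particular
$\Lambda (x , t_x) > 0$ for all $x \in X$, almost surely.  The compensators
of $S$ and $S'$ are therefore
$$\one_{\{ u < \Lambda (x,t) \}} \, dx \, dt \, du \, dw
   \qquad \mbox{and} \qquad
   \one_{\{ u \geq \Lambda (x,t) \}} \, dx \, dt \, du \, dw \, .$$
Their sum is deterministic, and almost surely no two points have the same
time.  By Watanabe's theorem, $S \cup S'$ has the law of $\Pi$.

Take $\Pi = S \cup S'$.  By construction $S$ solves~\eqref{eq:fixed}.
Hence $S = \Phi (\Pi)$, so $\Phi (\Pi)$ is almost surely a solution and its
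locations form $X$.  From $\Pi$ we now recover $S$, then the function
$\Lambda$, and then $\Xh$ and $\Pi'$.  The equivariant map
$(\Xh , \Pi') \mapsto \Pi$ is therefore an isomorphism.  \qed

\subsection{Exchanging noise for marks}

From here on, $X$ satisfies the hypotheses of Theorem~\ref{th:main}.  It
is a factor of $Z$, so it is ergodic and almost surely infinite.
Likewise, $r$-pairs occur almost surely whenever they occur with positive
probability.

\begin{lem} \label{lem:frames}
Almost surely, distinct unordered pairs of points of $X$ have distinct
distances.  Moreover one can choose $g(X,x) \in G$ for $x \in X$, in a
Borel way, so that $g(X,x) \, o = x$ and $g(hX,hx) = h \, g(X,x)$ for all
$h \in G$.
\end{lem}

\begin{proof}
The points of $X$ are among the locations of $\Pi$.  Hence, if a null set
$N(F) \subseteq M$ is assigned measurably to each finite set $F$, then
almost surely no finite $F \subseteq X$ has a point of $X \setminus F$ in
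$N(F)$.  Spheres are null sets, and the first assertion follows.

It follows in turn that an isometry preserving $X$ fixes each point of
$X$.  For finite nonempty $F \subseteq X$ let $G_F$ be the pointwise
stabilizer of $F$, a compact Lie group.  Closed subgroups of a compact Lie
group satisfy the descending chain condition, so the stabilizer of $X$
equals $G_F$ for some $F$.  If $G_F$ were nontrivial, its fixed set would
be a null set containing $X \setminus F$, and almost surely this does not
happen.  So $X$ has trivial stabilizer.

The compact group $G_{\{ o \}}$ acts freely on the Borel set of
configurations that contain $o$ and have trivial stabilizer.  Choose a
Borel set $C$ meeting each of these orbits exactly once.  Let $g(X,x)$ be
the unique $g \in G$ with $go = x$ and $g^{-1} X \in C$.
\end{proof}

\begin{lem} \label{lem:marks}
Let $\Omega$ consist of $X$ and possibly some jointly invariant marks, and
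let $S \subseteq X$ be an almost surely nonempty set that is an equivariant
function of $\Omega$.  Then $\Omega \times Z$ is isomorphic to $\Omega$
together with independent uniform $[0,1]$ marks on the points of $S$.  The
isomorphism is the identity on $\Omega$.
\end{lem}

\begin{proof}
The Voronoi cells $V_x$ of the points $x \in S$ have positive volume, and
they partition $M$ up to a null set.  Given $\Omega$, the restrictions of
$Z$ to the sets $V_x \times [0,\infty)$ are independent.  Move the
restriction belonging to $x$ by $g(X,x)^{-1}$.  Its conditional law is
nonatomic and depends measurably on $g(X,x)^{-1} S$.  Fix a Borel
identification of the space of configurations with $[0,1]$, and let the
mark of $x$ be the value of the conditional distribution function at the
observed configuration.  Given $\Omega$, these marks are independent and
uniform, and they determine $Z$ almost surely.  The construction is
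equivariant by Lemma~\ref{lem:frames}.
\end{proof}

Let $\JJ$ be the set of factor maps $\xi$ from $Z$ to $X$ that occur as the
first coordinate of an isomorphism $Z \cong X \times Z'$, with $Z'$ a copy
of $Z$.  Theorem~\ref{th:thin} and Lemma~\ref{lem:marks} give
$$\Pi \cong \Xh \times \Pi' \cong X \times Z \times \Pi'
   \cong X \times Z' \, .$$
So $\sigma$ belongs to $\JJ$ under any identification of $\Pi$ with $Z$.
The same is true of $\sigma \circ \Theta$ for every equivariant
automorphism $\Theta$ of $\Pi$.

\subsection{Writing messages into distances} \label{ss:writing}

For an event $E$ of $Z$ and a factor map $\xi$, put
$${\rm err} (E , \xi) := \inf_f \E \, | \one_E - f(\xi) | \, ,$$
the infimum being over Borel functions $f$ with values in $[0,1]$.  The
next lemma says that an arbitrarily small change in $\xi$ lets it see any
given event.

\begin{lem} \label{lem:write}
Let $\xi \in \JJ$, let $E$ be an event and let $\ee > 0$.  There are
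$\xi_n \in \JJ$ such that $\xi_n \to \xi$ in probability and
$\limsup_n {\rm err} (E , \xi_n) \leq 4 \ee$.
\end{lem}

\begin{proof}
We arrange for the information in $E$ to be carried by the messages of
$r$-pairs.  We then move one point of each pair very slightly, so that the
remote digits of the distance between the two points spell out the
message.

\medskip\noindent{\em Step 1: localizing the event.}
Identify $Z$ with $X \times Z'$ so that $\xi = X$.  Split the second
coordinate of $Z'$ into two sets of infinite measure, the first containing
a long initial interval.  This gives $Z' = Z_1 \times Z_2$, with $E$ within
probability $\ee$ of an event determined by $(X , Z_1)$.  By
Lemma~\ref{lem:marks}, replace $Z_1$ by independent uniform marks
$(m_x)_{x \in X}$.  For some $R$, the event $E$ is within probability
$2\ee$ of an event $E'$ determined by $X$ and the marks $m_x$ with
$x \in B_R$.

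Choose a small $\eta > 0$, a large integer $\ell$, and then a small $r$, so
that
\begin{equation} \label{eq:choice}
\rho \, \vol (B_R) \left( 2 \eta + \frac{1}{\ell}
   + \frac{\rho}{\eta} \, \vol (B_{4r}) \right) < \ee \, .
\end{equation}
We also require that $r$ be less than the injectivity radius of $M$ and
that $r$-pairs occur.

\medskip\noindent{\em Step 2: sending the marks to the pairs.}
Say that a point of $X$ is served by the $r$-pair nearest to it; there are
no ties, by Lemma~\ref{lem:frames}.  Each $r$-pair $p$ serves its own two
points and, by mass transport, only finitely many others.  List the two
points of $p$ first, in order of their distance from $X \setminus p$, and
then the other points served by $p$ in order of their distance from $p$.
Interleave the binary digits of their marks $m_x$ to form a number
$W_p \in [0,1]$.  Given $X$, the numbers $W_p$ are independent and uniform,
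and they determine all the $m_x$.

Let $p_1 , \ldots , p_J$ be the pairs that serve points of $B_R$, listed as
a Borel function of $X$.  Then $\E J \leq \rho \, \vol (B_R)$, and $E'$ is
determined by $X$ and $W_{p_1} , \ldots , W_{p_J}$.  Choose a continuous
function $f$, with values in $[0,1]$, of a configuration and a finite list
of numbers, such that
\begin{equation} \label{eq:f}
\E \, \big| \one_E - f (X ; W_{p_1} , \ldots , W_{p_J}) \big| < 3 \ee \, .
\end{equation}

Write $Z_2 = Z_3 \times Z_4 \times \Pi'$, a product of three copies of $Z$.
By Lemma~\ref{lem:marks}, convert $Z_3$ into independent uniform marks
$(t_x , a_x)$ on $X$.  In each $r$-pair $p$, give the point $y$ that is born
later the message $w_y = W_p$.  By Lemma~\ref{lem:marks} again, convert
$Z_4$ into independent uniform messages on all the remaining points of $X$.
Given $X$ and the marks $(t_x , a_x)$, the messages are independent and
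uniform, and every step can be reversed.  We have therefore identified $Z$
with $\Xh \times \Pi'$.  By Theorem~\ref{th:thin} we have identified it
with $\Pi$, in such a way that $\xi = \sigma (\Pi)$.

\medskip\noindent{\em Step 3: an automorphism of $\Pi$.}
Fix $n \geq 1$.  For $x \in M$ we define an involution $\tau_x$ of the set
of pairs $(y,w)$ with $d(x,y) < r$ and $w \in [0,1]$.  In geodesic polar
coordinates $y = \exp_x (s \theta)$, volume has the form
$h(s,\theta) \, ds \, d\theta$, where $h$ is continuous and is positive for
$0 < s < r$.  Divide $[0,r)$ into $2^n$ equal intervals.  Let $I$ be the one
containing $s$, and let $q \in [0,1]$ be the quantile of $s$ for the
probability measure on $I$ proportional to $h(s,\theta) \, ds$.  The map
$\tau_x$ keeps $\theta$ and $I$ fixed and exchanges the first $n$ binary
digits of $q$ with those of $w$.  It preserves the measure $dy \, dw$, and
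it moves $y$ by at most $r 2^{-n}$.  The family $(\tau_x)$ is equivariant.

Call a candidate \Em{active} if its time is less than $1 - \eta$ and its
height is less than $\rho / \eta$.  Divide $[0 , 1-\eta)$ into $\ell$ equal
time slots.  For $k = 2 , \ldots , \ell$ in turn, perform the following
operation on the current configuration.  Among the active candidates in
slots $1 , \ldots , k-1$, call one an \Em{anchor} if no other is located
within distance $2r$ of it.  Whenever an active candidate in slot $k$ is at
distance less than $r$ from an anchor at $x$, apply $\tau_x$ to its location
and message.

The balls of radius $r$ about the anchors are disjoint.  So, given the
earlier slots, this operation applies a fixed intensity preserving
involution to the candidates in slot $k$.  It is therefore an equivariant
automorphism of $\Pi$.  Let $\Theta_n$ be the composition of the $\ell - 1$
operations, and put $\xi_n = \sigma (\Theta_n \Pi) \in \JJ$.

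The map $\Theta_n$ leaves all times and heights unchanged and moves each
location by at most $r 2^{-n}$.  Thus $\Theta_n \Pi \to \Pi$ once messages
are ignored, and messages have no effect on which candidates belong to the
solution of~\eqref{eq:fixed}.  Apply Lemma~\ref{lem:lusin} to the
configurations without messages.  We obtain, in probability,
\begin{equation} \label{eq:conv}
\Phi (\Theta_n \Pi) \to \Phi (\Pi) \, , \qquad \xi_n \to X \, , \qquad
   (p_j (\xi_n))_{j \leq J(\xi_n)} \to (p_j)_{j \leq J} \, .
\end{equation}
The first limit refers to locations, times and heights.  In the last, the
Borel rule of Step~2 is applied to $\xi_n$ in place of $X$.

\medskip\noindent{\em Step 4: reading the messages.}
Let $p = \{ x,y \}$ be an $r$-pair of $X$, with $x$ born first.  Call $p$
\Em{good} if both points are born before time $1 - \eta$, in different
slots, and no active candidate other than these two is within distance $4r$
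of $x$.  By (C1), the two candidates of a good pair are active.  Given
$\Xh$, the candidates outside the solution form a Poisson process whose
intensity is at most that of $\Pi$.  Hence, given $X$, the probability that
$p$ is not good is at most
$2 \eta + 1/\ell + \rho \, \eta^{-1} \vol (B_{4r})$.
By~\eqref{eq:choice}, all of $p_1 , \ldots , p_J$ are good outside an event
of probability less than $\ee$.  This event does not depend on $n$.

Suppose that $p$ is good.  Every other active candidate stays at distance
more than $3r$ from $x$ throughout the operations.  So $x$ is never moved,
and it is an anchor when the slot of $y$ is processed.  The point $y$ is
then moved to a point $y_n$ on the same geodesic ray from $x$, and the
quantile of $d(x , y_n)$ in its interval $I$ is within $2^{-n}$ of $W_p$.
As $n \to \infty$, the interval $I$ shrinks to $d(x,y) > 0$, and the ratio
of the largest to the smallest value of $h(\cdot , \theta)$ on $I$ tends to
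one.  It follows that
\begin{equation} \label{eq:read}
{\rm frac} \big( 2^n d(x , y_n) / r \big) \to W_p \, ,
\end{equation}
where frac denotes the fractional part.

Candidates form a discrete set in location, time and height.  So the first
limit in~\eqref{eq:conv} shows that, for a good pair $p_j = \{ x,y \}$, the
points $x$ and $y_n$ belong to $\xi_n$ with probability tending to one.  The
other two limits then show that $p_j (\xi_n) = \{ x , y_n \}$ with
probability tending to one.  Define
$$W_j^n := {\rm frac} \big( 2^n \, {\rm diam} (p_j (\xi_n)) / r \big) \, ,$$
which is a function of $\xi_n$ alone.  By~\eqref{eq:conv}
and~\eqref{eq:read}, on the event that $p_1 , \ldots , p_J$ are all good,
$$f \big( \xi_n ; W_1^n , \ldots , W_{J(\xi_n)}^n \big)
   \to f (X ; W_{p_1} , \ldots , W_{p_J})$$
in probability.  Together with~\eqref{eq:f}, this gives
$\limsup_n {\rm err} (E , \xi_n) \leq 4 \ee$.
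\end{proof}

\subsection{Proof of Theorems~\ref{th:main} and~\ref{th:det}}

Let $\overline{\JJ}$ be the closure of $\JJ$ under convergence in
probability.  It is a nonempty, completely metrizable space.  Each of its
elements has the law of $X$ and commutes almost surely with each
$g \in G$, because both properties pass to limits.  For an event $E$ and
$\ee > 0$, the set
$$\{ \xi \in \overline{\JJ} : {\rm err} (E , \xi) < \ee \}$$
is open by Lemma~\ref{lem:lusin} and dense by Lemma~\ref{lem:write}.  Let
$E$ range over a countable dense family in the measure algebra of $Z$, and
let $\ee$ range over the positive rationals.  Baire's theorem provides a
$\xi$ lying in all of these sets.  Every event of $Z$ then agrees almost
surely with an event determined by $\xi$.  Since the spaces are standard,
$\xi$ is an isomorphism from $Z$ to $X$.

A Poisson process on $M$ of any positive intensity also has the covering
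property and has close pairs.  It too is isomorphic to $Z$, and hence to
$X$.  This proves Theorem~\ref{th:main}.  Theorem~\ref{th:det} follows from
Propositions~\ref{pr:cover} and~\ref{pr:pairs}.  \qed

\section{Applications} \label{sec:examples}

\subsection{The hyperbolic plane}

Let $M$ be the unit disk with area element
$4 (1 - |z|^2)^{-2} \, dA(z)$, and let $G$ be its full isometry group.  This
group is unimodular and not amenable.

\begin{example}[Bergman kernels] \label{eg:bergman}
For $\alpha > 0$, the kernel
$$K_\alpha (z,w) = \frac{\alpha}{4\pi} \;
   \frac{\big[ (1 - |z|^2)(1 - |w|^2) \big]^{(\alpha+1)/2}}
        {(1 - z \overline{w})^{\alpha+1}}$$
defines an orthogonal projection on $L^2(M)$.  It
satisfies~\eqref{eq:gauge} for M\"obius maps, and reflection in the real
axis conjugates it.  By Theorem~\ref{th:det}, all these processes are
isomorphic to the Poisson process, and so to one another.  For $\alpha = 1$
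the process is the zero set of $\sum_n a_n z^n$~\cite{PV}, which proves
Theorem~\ref{th:zeros}.  For integer $\alpha$ it is the set of $z$ at which
$\sum_n G_n z^n$ is singular, where the $G_n$ are independent
$\alpha \times \alpha$ matrices of independent standard complex
Gaussians~\cite{Kri}.
\end{example}

Peres and Vir\'ag~\cite{PV} also proved that the zeros of
$\sum_n a_n z^n$ almost surely determine its modulus.  The conclusion
therefore extends from the zeros to the modulus itself.

\begin{cor}
The isometry invariant random field
$(1 - |z|^2)^{1/2} \, \big| \sum_n a_n z^n \big|$ is isomorphic to the
Poisson process on the hyperbolic plane.
\end{cor}

In particular, this field and the Poisson process have the same value for
every isomorphism invariant, including the sofic entropy of~\cite{Bowen}.

\subsection{Euclidean space}

\begin{example}[Ginibre process]
The kernel
$\pi^{-1} \exp \big( z \overline{w} - (|z|^2 + |w|^2)/2 \big)$ is an
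invariant kernel for the group of all isometries of the plane.  The Ginibre
process is therefore isomorphic to the Poisson process by a map that
commutes with translations, rotations and reflections.
\end{example}

\begin{example}[translation invariant kernels]
Let $K(x,y) = \int e^{2\pi i \, (x-y) \cdot \omega} \varphi (\omega) \,
d\omega$, where $\varphi : \R^d \to [0,1]$ has a finite positive integral.
Taking $G = \R^d$ recovers the theorem of~\cite{Osada}, without any use of
the Ornstein--Weiss theory.  If $\varphi$ is radial, the isomorphism can be
chosen to commute with all isometries.
\end{example}

\subsection{Other spaces and discrete groups}

\begin{example}[free fermions]
Let $M$ be a symmetric space of noncompact type, or a connected noncompact
unimodular Lie group with a left invariant metric.  Let $\mathcal{L} \geq 0$
be its Laplacian.  Suppose that $\varphi : [0,\infty) \to [0,1]$ is Borel,
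that $\varphi (s) \leq C e^{-\beta s}$ for some $\beta > 0$, and that
$\varphi (\mathcal{L}) \neq 0$.  Then $\varphi (\mathcal{L})$ is a bounded
operator placed between two copies of $e^{-\beta \mathcal{L}/2}$, so it has
a continuous invariant kernel.  Theorem~\ref{th:det} applies.  Indicators of
bounded intervals and Fermi--Dirac functions give the free Fermi gas at zero
and at positive temperature.
\end{example}

An isomorphism for $G$ is also an isomorphism for each of its subgroups.
If $\Gamma < G$ is discrete, then the restrictions of $Z$ to the translates
of a fundamental domain are independent copies of one nonatomic random
variable.  This gives the following.

\begin{cor}
Under any infinite discrete subgroup $\Gamma < G$, a determinantal point
process with an invariant kernel is isomorphic to the Bernoulli shift
$[0,1]^\Gamma$.
\end{cor}

\end{document}
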